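\documentclass[10pt]{amsart}
\usepackage[margin=3cm]{geometry}
\usepackage{amssymb}
\usepackage[T1]{fontenc}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conjecture}[theorem]{Conjecture}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\V}{\mathbb V}
\newcommand{\Qb}{\overline{\mathbb Q}}
\newcommand{\Fb}{\overline{\mathbb F}_p}
\newcommand{\G}{\mathbf G}
\newcommand{\M}{\mathbf M}
\newcommand{\NN}{\mathbf N}
\newcommand{\HH}{\mathbf H}
\newcommand{\LL}{\mathbf L}
\newcommand{\g}{\mathfrak g}
\newcommand{\m}{\mathfrak m}
\newcommand{\cS}{\mathcal S}
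\newcommand{\cX}{\mathcal X}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\cV}{\mathcal V}
\newcommand{\cW}{\mathcal W}
\newcommand{\cU}{\mathcal U}
\newcommand{\cP}{\mathcal P}
\newcommand{\Sh}{\mathrm{Sh}}
\newcommand{\Fil}{\mathrm{Fil}}
\newcommand{\Ad}{\mathrm{Ad}}
\newcommand{\ad}{\mathrm{ad}}
\newcommand{\der}{\mathrm{der}}
\newcommand{\typ}{\mathrm{typ}}
\newcommand{\anom}{\mathrm{anom}}
\newcommand{\vol}{\mathrm{vol}}
\newcommand{\End}{\mathrm{End}}
\newcommand{\Gal}{\mathrm{Gal}}
\newcommand{\HL}{\mathrm{HL}(S,\V^\otimes)}
\newcommand{\HLM}{\mathrm{HL}(S,\V^\otimes,\M)}

\title{Density of typical Hodge loci beyond abelian type}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The density criterion of Khelifa-Urbanik for typical Hodge loci excludes intersections of expected dimension zero. Baldi-Binyamini-Daw-Urbanik recently settled this case in simple Shimura varieties of abelian type. We settle it in an arbitrary simple Shimura variety, for every sub-datum which is either non-semisimple or of abelian type. It follows that the typical Hodge locus of a Hodge generic subvariety of a simple Shimura variety is empty or analytically dense, as conjectured by Baldi-Klingler-Ullmo, with the possible exception of certain triality forms of $D_4$. This covers all Shimura varieties of type $E_6$, $E_7$ and $D_m$ with $m\geq5$. The main new ingredient is a finiteness theorem for atypical points modulo $p$, with a bound polynomial in $p$.
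\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Context}
Let $\V$ be a polarizable $\Z$-variation of Hodge structures on a smooth irreducible quasi-projective complex variety $S$. Write $(\G,D)$ for its generic Hodge datum and $\Phi$ for its period map. A special subvariety $Y\subset S$ with generic Hodge datum $(\M,D_M)$ is \emph{typical} if
\[
\dim\Phi(Y)=\dim\Phi(S)+\dim D_M-\dim D .
\]
The union of the strict typical special subvarieties is denoted by $\HL_\typ$. Baldi-Klingler-Ullmo ask for a criterion for this set to be non-empty \cite[Quest. 2.9]{bku}, and they predict:

\begin{conjecture}[{\cite[Conj. 2.7]{bku}}]\label{bkuconj}
The set $\HL_\typ$ is either empty or analytically dense in $S$.
\end{conjecture}

Throughout the introduction we assume that the algebraic monodromy group of $\V$ equals $\G^\der$ and is $\Q$-simple. Let $\HLM$ be the locus where the Mumford-Tate group lies in a $\G(\Q)^+$-conjugate of $\M$, and let $\HLM_\typ$ be its typical part. Khelifa-Urbanik prove:

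\begin{theorem}[{\cite[Thm. 1.9]{ku}}]\label{kuthm}
Let $(\M,D_M)$ be a strict Hodge sub-datum with $\dim\Phi(S)+\dim D_M\geq\dim D$. Then $\HLM$ is analytically dense. If the inequality is strict, so is $\HLM_\typ$.
\end{theorem}

They conjecture that strictness is unnecessary \cite[Conj. 1.14]{ku}. In the case of equality the intersections are points, and functional transcendence alone cannot prevent all of them from carrying extra Hodge tensors. The best result known to us is the following.

\begin{theorem}[{\cite[Thm. 1.3, 1.4 and 3.1]{bbdu}}]\label{bbduthm}
Both conjectures hold if $(\G^\ad,D)$ is a Shimura datum of abelian type.
\end{theorem}

Its proof bounds the size of an extra Hodge tensor by means of the Masser-W\"ustholz estimates, so it needs an abelian variety.

\subsection{Our results}
Say that $\V$ is \emph{of Shimura type} if $(\G^\ad,D)$ is a connected Shimura datum. We say that a datum is \emph{of abelian type} if it has the same adjoint datum as a sub-datum of a Siegel datum.

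\subsubsection{The case of equality}

\begin{theorem}\label{main}
Let $\V$ be of Shimura type, and let $(\M,D_M)$ be a strict Hodge sub-datum with
\[
\dim\Phi(S)+\dim D_M=\dim D .
\]
Assume that one of the following holds:
\begin{itemize}
\item[(a)] the image of $\M$ in $\G^\ad$ is not semisimple;
\item[(b)] $(\M,D_M)$ is of abelian type.
\end{itemize}
Then the typical special subvarieties whose Mumford-Tate group is equal to a $\G(\Q)^+$-conjugate of $\M$ are analytically dense in $S$. In particular $\HLM_\typ$ is analytically dense.
\end{theorem}

There is no condition on the type of $\G$, and in case (a) there is none on the type of $\M$. We prove more precisely that along a sequence of Hecke correspondences, the proportion of intersection points with the full Mumford-Tate group tends to one (Theorem \ref{local}).

\subsubsection{Density of the typical Hodge locus}
Write $\G^\ad=\mathrm{Res}_{F/\Q}\HH$, with $F$ totally real and $\HH$ absolutely simple. Say that $\HH$ \emph{descends} if it is the base change of a group over a proper subfield of $F$. Let $c(\G,D)$ be the least codimension in $D$ of a strict Hodge sub-datum.

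\begin{theorem}\label{dichotomy}
Let $\V$ be of Shimura type. If $\HH$ is a triality form of $D_4$, assume that it does not descend. The following are equivalent:
\begin{itemize}
\item[(i)] $\HL_\typ$ is non-empty;
\item[(ii)] $\dim\Phi(S)\geq c(\G,D)$;
\item[(iii)] $\HL_\typ$ is analytically dense in $S$.
\end{itemize}
\end{theorem}

\begin{corollary}\label{exceptional}
Let $\V$ be of Shimura type.
\begin{itemize}
\item[(i)] Suppose that $\HH$ has type $E_7$ and that $D$ has $k$ irreducible factors. Then $\HL_\typ$ is analytically dense if $\dim\Phi(S)\geq11k$, and empty otherwise.
\item[(ii)] Suppose that $\HH$ has type $E_6$ and does not descend, for instance that $F=\Q$. Then the conclusion of Theorem \ref{main} holds for every sub-datum of complementary dimension.
\end{itemize}
\end{corollary}

\begin{remark}
We do not prove the two conjectures in full. We say nothing new about variations which are not of Shimura type. For those of Shimura type, \cite[Conj. 1.14]{ku} remains open for semisimple sub-data which are not of abelian type. Remark \ref{obstacle} locates the difficulty.
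\end{remark}

\subsubsection{Strategy}
In case (a) we do not try to bound the extra tensors. We intersect with the translates of a special subvariety by the $n$-th power of a Hecke correspondence at a fixed prime $\ell$. Most intersection points have height $O(n)$. From this we deduce that most of them have good unramified reduction at some prime $p$ of size $n^4$. By Theorem \ref{modp}, those with an extra Hodge tensor then fall into at most $p^C$ residue classes. On the other hand, the $\ell$-adic Frobenius shows that one residue class receives only an exponentially small proportion of the points.

\subsection{Related work}
Density of the loci $\HLM$, without control of the Mumford-Tate group at isolated points, was also obtained by Eterovi\'c-Scanlon \cite{es}. Khelifa \cite{kh} treats mixed variations. Our proof of case (b) follows the counting strategy of \cite{bbdu} and uses its estimate for Hodge tensors. What we add there is that the ambient Shimura variety need not carry abelian varieties. For subvarieties not defined over $\Qb$ we give a short specialization argument; see \cite[Rmk. 3.3]{bbdu} for a stronger result in that case.

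Theorem \ref{modp} is related to the local finiteness theorems for special points of Scanlon \cite{scanlon} and Buium-Poonen \cite{bp}. The idea that a formal subvariety stable under Frobenius must be homogeneous is familiar from work of Chai \cite{chai}.

\section{Recollections}

\subsection{Shimura varieties}
From now on $(\G,D)$ is a connected Shimura datum with $\G$ adjoint and $\Q$-simple, $\check D$ is the compact dual, and $q=\dim D$. For a neat compact open subgroup $K\subset\G(\mathbb A_f)$, let $\Sh$ be the Shimura variety of level $K$ and let $\pi:D\to\Sh$ be the map $x\mapsto[x,1]$. We embed $\Sh$ in projective space through its Baily-Borel compactification, using a power of the canonical bundle, and write $h$ for the logarithmic Weil height.

We fix a closed irreducible Hodge generic subvariety $X\subset\pi(D)$ of dimension $d\geq1$, and a sub-datum $(\M,D_M)$ of dimension $q-d$. Here $\M$ is the generic Mumford-Tate group on $D_M$. Let $Z$ be the Shimura variety of $\M$ of level $K\cap\M(\mathbb A_f)$. The map $Z\to\Sh$ is finite and unramified. Special subvarieties are defined over $\Qb$, and their Galois conjugates are special \cite[Ch. II]{milne}.

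Let $\g,\m$ be the Lie algebras of $\G,\M$, and let $V=\End(\g)$. For a Mumford-Tate subgroup $\NN\subset\G$, let $e_\NN\in V^\NN$ be the projector onto its Lie algebra which is orthogonal for the Killing form. If $x\in D_M$ has Mumford-Tate group $\NN\neq\M$, then
\begin{equation}\label{extra}
V^\NN\neq V^\M .
\end{equation}
Indeed, if $\M$ fixed $e_\NN$, then $\NN$ would be normal in $\M$, and every point of $D_M$ would factor through $\NN_\R$.

\subsection{Functional transcendence}
For an irreducible $Y\subset X$, let $q_Y$ be the dimension of the smallest weakly special subvariety of $\Sh$ containing $Y$. Let $X^\anom$ be the union of the positive-dimensional $Y$ with $\dim Y>d+q_Y-q$. It is Zariski closed \cite[Thm. 7.2]{dr}. It contains no Hodge generic point, because $q_Y=q$ for every positive-dimensional $Y$ through such a point.

\begin{lemma}\label{as}
Let $A\subset\check D$ be an algebraic subvariety of dimension at most $q-d$. If $A\cap\pi^{-1}(X)$ has positive dimension at $x$, then $\pi(x)\in X^\anom$.
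\end{lemma}

\begin{proof}
Let $B$ be a positive-dimensional analytic component through $x$, and let $Y$ be the Zariski closure of $\pi(B)$. The Ax-Schanuel theorem \cite{mpt} gives $\dim Y+\dim A\geq q_Y+\dim B$. Hence $\dim Y>d+q_Y-q$.
\end{proof}

\subsection{Frobenius structures}
Let $E\subset\C$ be a Galois number field containing the reflex fields of $\G$ and $\M$, and let $\mathcal O=\mathcal O_E[1/N]$. We enlarge $E$ and $N$ finitely many times without comment. The representation $V$ defines a filtered flat bundle on $\Sh$. We spread it out to $(\cV,\nabla,\Fil)$ on a smooth model $\cS/\mathcal O$, and write $\theta$ for the graded of $\nabla$.

By a \emph{split prime} we mean a prime $p\nmid N$ which splits completely in $E$, together with an embedding $\Qb\subset\Qb_p$. Put $W=W(\Fb)$. Frobenius lifts are denoted by $\sigma$.

\begin{theorem}[{\cite[\S7 and Appendix]{pst}, \cite[Thm. 1.2]{dllz}; see also \cite{bst}}]\label{fl}
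Suppose that $\G$ has real rank at least two. For all large split primes $p$, the $p$-adic local system attached to $V$ is crystalline on $\cS_W$, and its Fontaine-Laffaille module is the $p$-adic completion of $(\cV,\nabla,\Fil)$. The resulting de Rham comparison is compatible with morphisms of Shimura data.
\end{theorem}

We use only the following two consequences.

\begin{itemize}
\item[(F1)] The completion of $(\cV,\nabla)$ is a crystal with a horizontal Frobenius $\varphi$, defined after inverting $p$. One has $\varphi(\Fil^0)\subset\cV$, and the matrices of $p^2\varphi$ and $p^2\varphi^{-1}$ are integral. For $k$ perfect and $s\in\cS(W(k))$, we write $\varphi_s$ for the induced semilinear map on $\cV_s[1/p]$.
\item[(F2)] If $s\in\cS(W)$ is algebraic, the de Rham realizations of the Hodge classes of $V$ at $s$ lie in the $\Qb_p$-span of $\{w\in\Fil^0\cV_s:\varphi_sw=w\}$.
\end{itemize}
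To see (F2), apply the comparison to the Shimura variety of the Mumford-Tate group $\NN$ of $s$. It identifies these classes with elements of $V^\NN\otimes\Qb_p$. The space $V^\NN\otimes\Q_p$ is fixed by an open subgroup of inertia, hence by all of inertia since the representation is crystalline. So it lies in $\Fil^0D_{\mathrm{cris}}^{\varphi=1}$.

\subsection{Heights and counting}
Effective cycles $Y$ in a fixed projective space over $\Qb$ have a non-negative additive height $h(Y)$, which for points is the Weil height up to $O(1)$. It has the following properties \cite{bgs,zhang}.
\begin{itemize}
\item[(H1)] If a fixed form $P$ vanishes on no component of $Y$, then $h(Y\cdot\mathrm{div}P)\ll_P h(Y)+\deg Y$.
\item[(H2)] If the points of height at most $h_0$ are Zariski dense in $Y$, then $h(Y)\ll(h_0+1)\deg Y$.
\end{itemize}
The next two results are needed only in case (b).

\begin{theorem}[{\cite[Thm. 1.5]{bbdu}}]\label{mw}
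Fix a dimension and a tensor construction of weight zero. There are $c,\kappa>0$ with the following property. For every principally polarized abelian variety $A$ of that dimension over a number field $L$, the lattice of integral Hodge tensors has discriminant at most $c\max([L:\Q],h_{\mathrm{Falt}}(A))^\kappa$.
\end{theorem}

\begin{theorem}[{\cite[Cor. 7.2]{hp}}]\label{pw}
Let $\Xi\subset\R^a\times\R^b$ be definable in $\R_{\mathrm{an}}$ and let $\epsilon>0$. There is $c>0$ with the following property. Suppose that the points of $\Xi$ whose first coordinate is rational of multiplicative height at most $T$ have more than $cT^\epsilon$ second coordinates. Then $\Xi$ contains a definable path whose first coordinate is semi-algebraic and whose second coordinate is non-constant.
\end{theorem}

\section{Density of typical special points}

\subsection{Hecke translates}
Fix a prime $\ell\geq5$ such that $\G$ splits over $\Q_\ell$, a Chevalley model, and a Borel subgroup with a maximal torus. We take $K=K^\ell K_\ell$, where $K_\ell$ is the kernel of reduction modulo $\ell$, with Haar measure of mass one. Let $\alpha\in\G(\Q_\ell)$ be the value at $\ell$ of the sum of the positive coroots. Put
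\[
K_n=K_\ell\cap\alpha^nK_\ell\alpha^{-n},\qquad K_n'=\alpha^{-n}K_n\alpha^n,\qquad\Delta_n=[K_\ell:K_n].
\]
Let $\widetilde\Sh\to\Sh$ and $\widetilde Z\to Z$ be the towers of infinite level at $\ell$, and let $\Sh_n=\widetilde\Sh/K_n$. The maps $\tilde x\mapsto\tilde x$ and $\tilde x\mapsto\tilde x\alpha^n$ induce finite \'etale maps $r_1,r_2:\Sh_n\to\Sh$. By the Iwahori factorization of $K_\ell$ we have $\Delta_n=\Delta_1^n$, and $\Sh_n$ is the $n$-fold fibre product of the correspondence $\Sh_1$ with itself.

Let $Z_n=Z\times_{\Sh,r_1}\Sh_n$. A point $u\in Z_n$ is a chain $(z,u_1,\dots,u_n)$ with $z=z(u)\in Z$ and $u_i\in\Sh_1$. Its endpoint is $s(u)=r_2(u_n)$. It can also be represented by a pair $(\tilde z,k')\in\widetilde Z\times K_\ell$, and then $s(u)$ is the image of $\tilde zk'\alpha^n$.

Let $\G(\Q)^\dagger$ be the image of the rational points of the simply connected cover, and let $\Gamma=K\cap\G(\Q)^\dagger$. By strong approximation we can choose $a_n\in\G(\Q)^\dagger\cap K\alpha^{-n}K$. The closure of $\Gamma$ in $K_\ell$ is open, so $\#(\Gamma\backslash\Gamma a_n\Gamma)\asymp\Delta_n$. These finite sets equidistribute in $\Gamma\backslash\G(\R)^+$ \cite{eo}. Thus for any small ball $U\subset\G(\R)^+$ and large $n$,
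\begin{equation}\label{equi}
\#(U\cap\Gamma a_n\Gamma)\asymp\Delta_n .
\end{equation}

\subsection{Statement of the result}
Suppose that $g_0D_M$ meets $\pi^{-1}(X)$ transversally at a smooth point $g_0x_0$, where $g_0\in\G(\R)^+$. Let $U$ be a small ball around $g_0$. For $g\in U$ the nearby intersection point is $g\,x(g)$, where $x:U\to D_M$ is real analytic. Put $s(g)=\pi(g\,x(g))$. The map $s:U\to X$ is a submersion, since the action map $\G(\R)^+\times D_M\to D$ is one.

\begin{theorem}\label{local}
Assume that $\M$ is not semisimple, or that $(\M,D_M)$ is of abelian type. Then the proportion of $g\in U\cap\Gamma a_n\Gamma$ for which $x(g)$ has Mumford-Tate group $\M$ tends to $1$ as $n\to\infty$.
\end{theorem}

For $g\in U\cap\Gamma a_n\Gamma$, write $g=k\alpha^{-n}k'^{-1}$ in $\G(\Q_\ell)$ with $k,k'\in K_\ell$. The pair $([x(g),1],k')$ defines a point $u_g\in Z_n$ with $s(u_g)=s(g)$. If $u_g=u_{g'}$, then $x(g)=x(g')$ and $g'g^{-1}\in K$, so $g=g'$ because $U$ is small.

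\subsection{Intermediate results}
In this subsection and the next, $X$ is defined over $E$. Constants never depend on $n$ or $p$.

Decompose $V_{\Q_\ell}$ into irreducible $\G$-modules. Let $V_i$ be those in which $e_\M$ has a non-zero component $w_i$, and let $v_i\in V_i$ be a highest weight vector. The Lie algebra $\g_\ell=\g\otimes\Q_\ell$ acts faithfully on $\bigoplus V_i$. Otherwise a simple factor would normalize $\m$. The normalizer is defined over $\Q$, so all the factors would, and $\m$ would be an ideal.

Let $c_i(k')$ be the highest weight coordinate of $k'^{-1}w_i$. It is a non-zero regular function of $k'$. Hence the set
\[
\Omega_\eta=\{k'\in K_\ell:|c_i(k')|\geq\eta\text{ for all }i\}
\]
has measure tending to $1$ as $\eta\to0$. Call $u\in Z_n$ \emph{$\eta$-regular} if it has a representative $(\tilde z,k')$ with $k'\in\Omega_\eta$. The $\eta$-regular points form a Galois-stable union of connected components of $Z_n$.

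\begin{lemma}\label{elladic}
There is $c>0$ with the following property. For every non-zero $Y\in\g_\ell$, the elements $k\in K_\ell$ such that
\[
Y\in\Ad(k\alpha^{-n}k'^{-1})\,\m_\ell\quad\text{for some }k'\in\Omega_\eta
\]
lie in $O_\eta(\ell^{-cn}\Delta_n)$ cosets of $K_n'$. The bound is uniform in $Y$.
\end{lemma}

Let $X^\circ\subset X$ be a smooth dense affine open subset defined over $E$, along which $X$ is cut out in $\Sh$ by forms $P_1,\dots,P_{q-d}$ with independent differentials. Let $I_n$ be the finite Galois-stable set of points $u\in Z_n$ such that $s(u)\in X^\circ$ and $s$ is transversal to $X$ at $u$.

\begin{proposition}\label{heights}
We have $\#I_n\ll\Delta_n$ and $\sum_{u\in I_n}h(s(u))\ll n\Delta_n$. The number of $u\in I_n$ which are not $\eta$-regular is $O(\vol(K_\ell\smallsetminus\Omega_\eta)\Delta_n)$.
\end{proposition}

Spread out $X^\circ$, $Z$ and $\Sh_1$ to smooth $\mathcal O$-schemes $\cX^\circ$, $\cZ$ and $\cS_1$, so that $\cZ\to\cS$ is finite unramified and both maps $\cS_1\to\cS$ are finite \'etale. Fibre products give models $\cS_n$ and $\cZ_n$ for all $n$. Call $u\in I_n$ \emph{good} at a split prime $p$ if it extends to a $W$-point of $\cZ_n\times_\cS\cX^\circ$ at which
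\[
T\cZ_n\oplus T\cX^\circ\longrightarrow T\cS
\]
is an isomorphism. The fibre product is \'etale over $\mathcal O$ at such a point, so distinct good points have distinct reductions.

\begin{proposition}\label{goodprime}
Fix $C_0>0$ and let $n$ be large. Let $\cP\subset I_n$ be stable under $\Gal(\Qb/E)$, with $h(s(u))\leq C_0n$ for all $u\in\cP$. Then at least half of the points of $\cP$ are good at some split prime $p\in[n^4,2n^4]$.
\end{proposition}

\subsection{Atypical points modulo \texorpdfstring{$p$}{p}}
Assume here that $\G$ has real rank at least two, and let $r=\dim V$. Over $\Sh$ there is a bundle with fibre $\check D$, which parametrizes the filtrations of $\cV$ that are $\G$-conjugate to $\Fil$. We spread it out over $\cS$. We also spread out the isomorphism between the two pull-backs of all these structures to $\cS_1$. For a geometric point $y$ of $\cS$ and a tuple $w$ of elements of $\Fil^0\cV_y$, let $\check D_w$ be the scheme of those filtrations at $y$ whose zeroth step contains $w$.

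\begin{definition}\label{defW}
Let $\cW$ be the set of points $(y,w)$ of the vector bundle $\Fil^0\cV^r$ over $\cX^\circ$ such that
\begin{itemize}
\item[(i)] the map $v\mapsto\theta(v)w$ is injective on $T_y\cX^\circ$;
\item[(ii)] $\check D_w$ has dimension less than $q-d$ at $\Fil_y$.
\end{itemize}
It is open by semicontinuity. For $m\geq1$, let $\Sigma_{p,m}\subset\cX^\circ(\Fb)$ be the set of reductions of the points $s$ for which there is $(s,w)\in\cW(W)$ with
\[
p^2\varphi_s(w)\equiv p^2w\pmod{p^m}.
\]
\end{definition}

\begin{lemma}\label{badreduce}
Let $p$ be a large split prime and let $u\in I_n$ be good at $p$. If $z(u)$ is not Hodge generic in $Z$, then $s(u)$ reduces into $\Sigma_{p,m}$ for every $m$.
\end{lemma}

\begin{theorem}\label{modp}
After shrinking $X^\circ$, there are $m$ and $C$ such that $\#\Sigma_{p,m}\leq p^C$ for all large split primes $p$.
\end{theorem}

\section{Proofs}

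\subsection{Proof of Lemma \ref{elladic}}
We may assume $\|Y\|=1$. For $k'\in\Omega_\eta$, the vector $\alpha^{-n}k'^{-1}w_i$ is a non-zero multiple of $v_i+O_\eta(\ell^{-n})$. If $k$ is as in the lemma, then $\Ad(k^{-1})Y$ kills this vector. Therefore
\[
f_Y(k):=\big((\Ad(k^{-1})Y)\,v_i\big)_i=O_\eta(\ell^{-n}).
\]
The group $K_n'$ preserves the lines spanned by the $v_i$ up to $O(\ell^{-n})$. So the same estimate holds on the whole coset $kK_n'$.

The linear map $Y\mapsto f_Y$ is injective, because the vectors $kv_i$ span $V_i$ and $\bigoplus V_i$ is faithful. Hence the sup norm of $f_Y$ on $K_\ell$ is bounded below. In big cell coordinates $K_\ell$ is a ball, and $f_Y$ is a polynomial map of bounded degree divided by a unit. A polynomial of bounded degree and sup norm one on an $\ell$-adic ball is smaller than $\epsilon$ only on a set of measure $O(\epsilon^c)$; this follows from Lagrange interpolation and Fubini. So the cosets in question have total measure $O_\eta(\ell^{-cn})$. \qed

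\subsection{Proof of Proposition \ref{heights}}
The maps $r_1,r_2$ extend to finite maps of Baily-Borel compactifications, and the two pull-backs of $\mathcal O(1)$ are isomorphic. For $n=1$ this gives
\begin{equation}\label{step}
|h(r_1(v))-h(r_2(v))|=O(1)\qquad(v\in\Sh_1(\Qb)).
\end{equation}
It also shows that the closure $Y$ of the cycle $s_*[Z_n]$ has degree $O(\Delta_n)$. The points of $Z$ whose image in $\Sh$ has height below a suitable constant are Zariski dense, and so are their preimages in $Z_n$. By \eqref{step}, the points of height $O(n)$ are Zariski dense in $Y$. Now (H2) gives $h(Y)\ll n\Delta_n$.

Cut $Z_n$ successively by $P_1\circ s,\dots,P_{q-d}\circ s$. Before each cut, discard the components on which the next form vanishes identically. By transversality, every point of $I_n$ survives in the final zero-cycle. At each stage we push forward by the finite map $s$ and apply B\'ezout's theorem and (H1). This gives the first two bounds.

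The components of $Z_n$ which are not $\eta$-regular have degree at most $\vol(K_\ell\smallsetminus\Omega_\eta)\Delta_n$ over $Z$. The same argument applied to them gives the last bound. \qed

\subsection{Proof of Proposition \ref{goodprime}}
\emph{Step 1 (Equations).} Cover $\cS$, $\cZ$, $\cS_1$ and $\cX^\circ$ by finitely many affine charts, each of which is a smooth complete intersection with \'etale coordinates. Choose them so that the preimage of a chart of $\cS$ under each of our maps is a union of charts. We may also arrange that $r_1^{-1}(\cU)\cap r_2^{-1}(\cU')$ is a union of charts for any two charts $\cU,\cU'$ of $\cS$.

For $u\in\cP$ choose compatible charts containing $z,u_1,\dots,u_n,s(u)$, making the same choice for Galois conjugate points. Let $x=(x_j)$ be the tuple of all their affine coordinates. It satisfies the equations of the charts. It also satisfies the equations saying that consecutive members of the chain have the same \'etale coordinates in $\cS$. Together these form a square system $(f_i)$ in $O(n)$ variables. Up to renaming variables, the $f_i$ come from a fixed finite list of polynomials over $\mathcal O$.

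By transversality, the Jacobian determinant $J$ at $x$ is non-zero. If $x$ has coordinates in $W$ and $J$ is a unit, then $u$ is good. By \eqref{step} each $x_j$ has height $O(n)$. Hence $h(x)=O(n^2)$ and $h(J)=O(n^3)$.

\emph{Step 2 (Ramification).} Fix a split prime, with valuation normalized by $v(p)=1$. Let $L=\Q_p(x)$, let $\mathfrak d$ be its different, and let $\tau=\max_j\max(0,-v(x_j))$. Write
\[
f_i(T)-f_i(T')=\sum_ja_{ij}(T,T')(T_j-T_j'),\qquad B=\det(a_{ij})=\sum_kb_k(T)b'_k(T'),
\]
where all polynomials have integral coefficients and the $b_k,b_k'$ have degree at most $C_1n$, for an integer $C_1\geq1$. Then $B(x,x)=J$, and $B(x,x')=0$ for every conjugate $x'\neq x$. It follows that
\[
J\gamma=\sum_kb_k(x)\,\mathrm{Tr}_{L/\Q_p}\big(b_k'(x)\gamma\big)\qquad(\gamma\in L).
\]
Take $v(\gamma)=C_1n\tau-v(\mathfrak d)$. The traces are then integral, and we obtain
\[
v(\mathfrak d)\leq e_p(u):=\max(0,v(J))+2C_1n\tau .
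\]
A ramified extension has $v(\mathfrak d)\geq1/2$. So if $e_p(u)<1/2$, then $L$ is unramified. All valuations are then integers, which forces $\tau=0$ and $v(J)=0$. Thus $u$ is good at $p$.

\emph{Step 3 (Averaging).} Choose one embedding for each completely split $p$. Since $\cP$ is Galois-stable, the definition of the height gives
\[
\sum_p\frac{\log p}{\#\cP}\sum_{u\in\cP}e_p(u)\ll\max_{u\in\cP}\big(h(J)+n\,h(x)\big)\ll n^3 .
\]
The sum of $\log p$ over the split primes in $[n^4,2n^4]$ is $\gg n^4$. So for one of them the average of $e_p$ on $\cP$ is $O(1/n)$. For large $n$, at least half of the points have $e_p(u)<1/2$. \qed

\subsection{Proof of Lemma \ref{badreduce}}
Decompose $V_\C=\bigoplus_jV^{(j)}$ into isotypic components for $\M$. This gives a decomposition $\cV|_\cZ=\bigoplus_j\cV^{(j)}$. The projector $e_\M$ gives a flat section of $\Fil^0\cV|_\cZ$. Call $j$ \emph{negative} if $\Fil^0\cV^{(j)}\neq\cV^{(j)}$. We claim that at every geometric point of $\cZ$:
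\begin{itemize}
\item[(1)] the kernel of $v\mapsto\theta(v)e_\M$ on $T\cS$ is $T\cZ$;
\item[(2)] if $j$ is negative and $0\neq w'\in\Fil^0\cV^{(j)}$, then $\check D_{(e_\M,w')}$ has dimension less than $q-d$ at $\Fil$.
\end{itemize}
Both conditions are constructible, so after enlarging $N$ it suffices to check them over $\C$. The kernel in (1) is the part of type $(-1,1)$ of the normalizer of $\m$. This normalizer is the sum of $\m$ and its centralizer, and the centralizer has type $(0,0)$. This proves (1). It also shows that $\check D_{e_\M}$ coincides with $\check D_M$ near $\Fil$. In (2), the $\M(\C)$-span of $w'$ is not contained in $\Fil^0$. So $w'$ cuts out a proper subvariety of $\check D_M$, which proves the claim.

Let $\NN\neq\M$ be the Mumford-Tate group of $z(u)$. Consider the sum of those $V^{(j)}$ which have non-zero $\NN$-invariants. It is defined over $\Q$ and self-dual, and $\M$ acts non-trivially on it by \eqref{extra}. Since $\M$ is a Mumford-Tate group, this sum is not purely of type $(0,0)$. So one of these $j$ is negative. Choose a primitive vector $w'$ of $\cV^{(j)}_{z(u)}$ over $\overline\Z_p$ in the span of the Hodge classes. Transport $e_\M$ and $w'$ along the chain $u$ to $\cV_s$, where $s=s(u)$.

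Let $\Lambda\subset\Fil^0\cV_s$ be the saturation of the span of the $\varphi_s$-fixed vectors of $\Fil^0\cV_s$. By (F1) we have $\varphi_s\Lambda\subset\Lambda$. The determinant of $\varphi_s$ on $\Lambda$ is a unit, because $\Lambda[1/p]$ has a fixed basis. Hence $\Lambda$ itself has a fixed basis, by Lang's theorem. Complete this basis by zeros to a tuple $w\in\Fil^0\cV_s^r$.

By (F2), the reductions of $e_\M$ and $w'$ lie in the span of the reduction of $w$. So (1) and the goodness of $u$ give condition (i) of Definition \ref{defW}, and (2) gives condition (ii). Thus $(s,w)\in\cW(W)$ and $\varphi_sw=w$. \qed

\subsection{Proof of Theorem \ref{modp}}
\emph{Step 1 (Finiteness implies a polynomial bound).} Spread out the Baily-Borel compactification to a flat projective model with normal fibres. Its boundary has codimension at least two in each fibre. Choose a form $H$, not vanishing on $X$, such that $\cU=\{H\neq0\}$ lies in $\cS$, has \'etale coordinates $t_i$, and trivializes $\cV$. Shrink $\cX^\circ$ so that it lies in $\cU$. Let $\Theta$ be the matrix of $p^2\varphi$ for the Frobenius lift $t_i\mapsto t_i^p$. Fix $m$, and let $p$ be large.

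We claim that $\Theta$ is given modulo $p^m$ by polynomials of degree $O_m(p)$. Cover $\cS$ by finitely many affine charts, and let $\sigma'$ be a Frobenius lift on one of them. The matrix of $p^2\varphi$ for $\sigma'$ is regular on that chart. One obtains $\Theta$ from it by a fixed change of basis and by Taylor's formula in the increments $t_i^p-\sigma'(t_i)$. Modulo $p^m$, only the terms of order less than $m$ occur. A function with a pole of order $b$ along $H=0$ is sent by $\sigma'$ to a function with a pole of order at most $(b+m)p$ modulo $p^m$. So $\Theta$ has poles of order $O_m(p)$ along $H=0$ on $\cS$. After multiplication by the corresponding power of $H$, its entries extend across the boundary, by normality and flatness. By Serre vanishing they come from forms of degree $O_m(p)$. This proves the claim.

Taylor's formula in the increments $t_i(s)^p-\sigma(t_i(s))$ expresses $p^2\varphi_s$ in terms of $\Theta(s)$ and $\sigma(s)$. The congruence in Definition \ref{defW} depends only on $(s,w)$ modulo $p^m$, and $\cW$ is smooth. In Witt coordinates, $\Sigma_{p,m}$ is therefore the projection of an open subset of an affine variety over $\Fb$, which is defined by equations of degree $p^{O_m(1)}$ in $O_m(1)$ variables. By B\'ezout's theorem this variety has $p^{O_m(1)}$ irreducible components. If $\Sigma_{p,m}$ is finite, each component contributes at most one point. So it suffices to prove finiteness, for some $X^\circ$ and $m$ and all large $p$.

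\emph{Step 2 (Passing to a limit).} Suppose that finiteness fails. Choose decreasing dense open subschemes $\cX_j\subset\cX^\circ$ whose intersection is the generic point. For each $j$ there is a split prime $p=p_j\geq j$ such that $\Sigma_{p,j}$ has infinitely many points in $\cX_j$. The variety of Step 1 then contains a curve with non-constant projection. Let $k$ be an algebraic closure of its function field. We obtain a point $(s,w)\in\cW(W(k))$ satisfying the congruence modulo $p^j$, such that the reduction $y\in\cX_j(k)$ of $s$ is not defined over $\Fb$.

One of the affine coordinates of $y$ is a separating element $t$ of $\Fb(y)$. Passing to a subsequence, we may use the same coordinate for all $j$. Let $k_0\subset k$ be the separable closure of $\Fb(t)$. Let $R$ be the completed strict henselization of $W[t]_{(p)}$, whose residue field is $k_0$. It has a Frobenius lift with $\sigma(t)=t^p$, a $\sigma$-equivariant embedding in $W(k)$, and a derivation $\partial=t\,d/dt$ with $\partial\sigma=p\sigma\partial$. Lift $y$ to $s_0\in\cX^\circ(R)$. By (F1), the module $s_0^*\cV^r[1/p]$ has a Frobenius $\varphi$ with $\nabla_\partial\varphi=p\varphi\nabla_\partial$. Over $W(k)$, Taylor's formula identifies it with $(\cV_s^r[1/p],\varphi_s)$.

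All these objects depend on $j$. Fix a non-principal ultrafilter on the set of indices. Take the ultraproducts of the rings $R/p^i$ and $W(k)/p^i$, and then the inverse limit over $i$. We get complete discrete valuation rings $R_\infty\subset W_\infty$ with common uniformizer $\varpi=(p_j)_j$. Their residue fields are the ultraproducts $k_0^*\subset k^*$, which have characteristic zero. Let $L_0\subset L$ be their fraction fields. They contain $E$.

We keep the same letters for the limits of the objects above. Then $\sigma$ is an automorphism of $L$ which preserves $L_0$, and $L^\sigma\subset L_0$. On the $L_0$-vector space $P=s_0^*\cV^r[1/\varpi]$ we have a semilinear map $\varphi$ with invertible matrix, and
\begin{equation}\label{horiz}
\nabla_\partial\varphi=\varpi\,\varphi\nabla_\partial .
\end{equation}
We have $(s,w)\in\cW(W_\infty)$, and $\varphi w=w$ in $P_L=P\otimes L\simeq\cV_s^r\otimes L$. By the choice of the $\cX_j$, the point $s\in X(L)$ is generic over $E$.

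We use the slope theory of difference modules over complete discretely valued fields \cite[\S\S14.4 and 14.6]{ked}. The module $P$ has a filtration with pure quotients of increasing slopes. Let $P_{<0}\subset P_{\leq0}$ be the evident steps and let $P_0=P_{\leq0}/P_{<0}$. Lang's theorem holds for all powers of $\sigma$ in $k_0^*$ and $k^*$, since it holds in each $k_0$ and $k$. It follows that $P_0$ has a basis of $\varphi$-fixed vectors over $L_0$. It also follows that the Dieudonn\'e-Manin theorem holds over $L$. So there are an integer $e\geq1$ and a basis $(b_i)$ of $P_{<0}\otimes L$ with
\[
\varphi^e(b_i)=\varpi^{-a_i}b_i,\qquad a_i\in\Z_{>0}.
\]

For a step $P'$ of the filtration, $\nabla_\partial$ induces a linear map $P'\to P/P'$. By \eqref{horiz} this map lowers slopes by one, so it is zero. Likewise $\nabla_\partial$ kills the $\varphi$-fixed vectors of $P_0$. The vector $w$ lies in $P_{\leq0}\otimes L$. Its image in $P_0\otimes L$ lies in $P_0$, because $L^\sigma\subset L_0$. Hence
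\begin{equation}\label{negative}
w\in w_0+P_{<0}\otimes L,\qquad\text{where }w_0\in P_{\leq0}\text{ and }\nabla_\partial w_0\in P_{<0}.
\end{equation}

\emph{Step 3 (Formal arcs).} Let $\mathcal D$ be the set of derivations of $W_\infty$ whose restriction to $R_\infty$ is $c\,\partial$ for some $c\in W_\infty$. They kill $\varpi$, so they are continuous. There is an element $\delta_1\in\mathcal D$ with $c=1$. To construct it, choose compatible coefficient fields $k_0^*\subset k^*$, extend $\partial|_{k_0^*}$ to $k^*$ using characteristic zero, and then extend by continuity.

For $\delta\in\mathcal D$, the pulled back connection on $P_L$ is $\nabla_\delta=c\nabla_\partial\otimes1+1\otimes\delta$. It agrees with the connection pulled back by $s$, since the Taylor isomorphism is horizontal. The derivation $\delta'=\sigma^{-1}\delta\sigma$ restricts to $\varpi\sigma^{-1}(c)\partial$, so it lies in $\mathcal D$. By \eqref{horiz},
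\begin{equation}\label{twist}
\nabla_\delta\,\varphi=\varphi\,\nabla_{\delta'} .
\end{equation}

The ring homomorphism $\exp(\varepsilon\delta):L\to L[[\varepsilon]]$ sends $s$ to a formal arc $s_\delta$ in $X$ through $s$. It sends $w$ to a section of $\Fil^0\cV^r$ along $s_\delta$. The parallel transport of this section back to $s$ is
\[
w_\delta=\sum_{j\geq0}\frac{\varepsilon^j}{j!}\nabla_\delta^jw .
\]
By \eqref{negative} we can write $w_\delta=w+\sum_i\xi_{\delta,i}\,b_i$ with $\xi_{\delta,i}\in\varepsilon L[[\varepsilon]]$. The arc $s_{\delta_1}$ is not constant, because one coordinate of $s$ is congruent to $t$ modulo $\varpi$, and $\delta_1t=t$ is a unit.

\emph{Step 4 (The arcs span a cone).} Let $I\subset L[[\xi]]$ be the ideal of series which vanish on $\xi_\delta$ for all $\delta\in\mathcal D$. It is radical. By \eqref{twist} we have $w_\delta=\varphi(w_{\delta'})$. Applying this $e$ times shows that $I$ is stable under
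\[
\Psi:\ \sum_\nu c_\nu\xi^\nu\longmapsto\sum_\nu\sigma^e(c_\nu)\,\varpi^{a\cdot\nu}\xi^\nu .
\]
Give $\xi_i$ the weight $a_i$. Modulo any power of the maximal ideal, the weight spaces are pure for $\Psi$, with distinct slopes. So every $\Psi$-stable subspace is graded. Since $I$ is closed, it contains the weighted homogeneous components of each of its elements.

Consider a point $s'$ in the formal neighbourhood of $s$ in $X$, and the condition
\begin{equation}\label{incidence}
\text{the parallel transport of }w+\textstyle\sum_i\xi_ib_i\text{ to }s'\text{ lies in }\Fil^0 .
\end{equation}
By Definition \ref{defW}(i), we can solve $d$ of these equations uniquely as $s'=\psi(\xi)$. The remaining equations become power series in $\xi$. Each pair $(s_\delta,\xi_\delta)$ satisfies \eqref{incidence}. So these series lie in $I$, and $s_\delta=\psi(\xi_\delta)$.

Since $s_{\delta_1}$ is not constant, some coordinate of $\psi-\psi(0)$ has a homogeneous component outside $I$. By the Nullstellensatz, this component is non-zero at a point $\xi^0$, with coordinates in $\overline L$, of the cone defined by the homogeneous elements of $I$. Put $\xi(\varepsilon)=(\varepsilon^{a_i}\xi_i^0)_i$ and
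\[
v(\varepsilon)=w+\sum_i\xi_i(\varepsilon)b_i,\qquad s(\varepsilon)=\psi(\xi(\varepsilon)).
\]
Then $v$ is a \emph{polynomial} in $\varepsilon$, the arc $s(\varepsilon)$ is not constant, and the transport of $v(\varepsilon)$ to $s(\varepsilon)$ lies in $\Fil^0$.

\emph{Step 5 (Using Ax-Schanuel).} The data $s$, $v$ and $s(\varepsilon)$ are defined over a finitely generated extension of $E$, which we embed in $\C$. The point $s$ lies on no proper $\Qb$-subvariety of $X$, so it is Hodge generic. The arc $s(\varepsilon)$ converges by the implicit function theorem. Lift it to an arc $x(\varepsilon)$ in $D$. In the corresponding flat trivialization, $(\varepsilon,x(\varepsilon))$ lies in the algebraic variety
\[
\{(\varepsilon,x)\in\C\times\check D:\ v(\varepsilon)\in\Fil^0_x\}.
\]
By Definition \ref{defW}(ii), this variety has dimension at most $q-d$ at $(0,x(0))$. So $x(\varepsilon)$ lies in a subvariety of $\check D$ of dimension at most $q-d$. Lemma \ref{as} gives $s\in X^\anom$, which is impossible for a Hodge generic point. \qed

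\subsection{Proof of Theorem \ref{local}}
Call $g$ \emph{bad} if $x(g)$ is not Hodge generic in $D_M$. We may assume $\dim D_M>0$, since otherwise no $g$ is bad.

\emph{Step 1 (Reduction to number fields).} Write $X$ as the fibre at a $\Qb$-generic point $b_0$ of a family $(X_b)$ of subvarieties of $\Sh$, over a smooth irreducible $\Qb$-variety $B$. After shrinking $B$, all fibres are irreducible and their smooth loci have the same monodromy. This monodromy is Zariski dense in $\G$, so the fibres are Hodge generic.

The transversal intersections persist for $b$ in a small ball around $b_0$, giving points $u_g(b)\in Z_n$. The locus of transversal intersections in $B\times Z_n$ is defined over $\Qb$ and \'etale over $B$. For fixed $g$, the points $(b,u_g(b))$ lie in one irreducible component of it, of which $(b_0,u_g)$ is a generic point. If $z(u_g)$ lies in a proper special subvariety of $Z$, then so does $z(u_g(b))$ for every $b$ in the ball. So it suffices to prove the theorem for one algebraic $b$ near $b_0$. We assume from now on that $X$ is defined over $E$.

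\emph{Step 2 (Selecting the points).} If $(\M,D_M)$ is not of abelian type, then neither is $(\G,D)$, and $\G$ has real rank at least two \cite[\S2.3]{deligne}. In that case choose $X^\circ$ and $m$ as in Theorem \ref{modp}.

The preimage in $U$ of a proper subvariety of $X$ is closed and has measure zero. By equidistribution, it suffices to treat small balls $U$ with $s(\overline U)\subset X^\circ\smallsetminus X^\anom$. Suppose that the theorem fails. By \eqref{equi}, there are $\gg\Delta_n$ bad elements for infinitely many $n$. By Proposition \ref{heights} we can fix $\eta$ and $C_0$ so that, for these $n$, the set
\[
\mathcal B_n=\{g\in U\cap\Gamma a_n\Gamma:\ g\text{ is bad},\ u_g\text{ is }\eta\text{-regular},\ h(s(g))\leq C_0n\}
\]
has $\gg\Delta_n$ elements.

\emph{Step 3 (The case where $\M$ is neither semisimple nor of abelian type).} Let $\cP\subset I_n$ be the set of conjugates over $E$ of the points $u_g$ with $g\in\mathcal B_n$. Every $u\in\cP$ is $\eta$-regular, and $z(u)$ is not Hodge generic. By Proposition \ref{goodprime}, there is a split prime $p\in[n^4,2n^4]$ at which $\gg\Delta_n$ points of $\cP$ are good. By Lemma \ref{badreduce} and Theorem \ref{modp}, their endpoints have at most $(2n^4)^C$ distinct reductions $y$. We get a contradiction if we show that each $y$ comes from $O(\ell^{-cn}\Delta_n)$ of these points.

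The covers $r_2:\cS_n\to\cS$ are finite \'etale, with generic fibres $\widetilde\Sh/K_n'$. The intersection of all the $K_n'$ lies in a Borel subgroup, so it contains no non-trivial normal subgroup of $K_\ell$. Taking Galois closures, we see that $\widetilde\Sh$ extends to a pro-\'etale $K_\ell$-torsor over $\cS$. Fix a point $\tilde y$ of this torsor above $y$. The Frobenius of the residue field of $y$ sends $\tilde y$ to $\tilde yf$ for some $f\in K_\ell$. Put $Y=\log f\in\g_\ell$.

Let $u\in\cP$ be a good point above $y$, represented by $(\tilde z,k')$ with $k'\in\Omega_\eta$. The point $\tilde zk'\alpha^n$ reduces to $\tilde yk$ for some $k\in K_\ell$. Let $\phi\in\Gal(\Qb_p/\Q_p)$ fix $u$ and lift the $j$-th power of the Frobenius of $y$, where $j\geq1$. Then $\phi(\tilde z)=\tilde z\gamma$ for some $\gamma\in K_\ell\cap\M(\Q_\ell)$. The Galois action commutes with $\G(\Q_\ell)$, so
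\begin{equation}\label{frob}
k^{-1}f^jk=(k'\alpha^n)^{-1}\gamma\,(k'\alpha^n).
\end{equation}

We claim that $\gamma\neq1$. The torus $\mathbf T=\M/\M^\der$ is non-trivial and compact over $\R$. Its Hodge cocharacter $\mu$ is non-trivial because $\M$ is a Mumford-Tate group, and it is defined over $E\subset\Q_p$. Suppose $\gamma=1$. Then $\phi$ fixes the image of $\tilde z$ in $\mathbf T(\Q)\backslash\mathbf T(\mathbb A_f)/K_{\mathbf T}^\ell$, for a compact subgroup $K^\ell_{\mathbf T}$ which is trivial at $\ell$. By the reciprocity law, $\phi$ acts on this set through an element of $\mu(p^i\Z_p^\times)\subset\mathbf T(\Q_p)$ with $i\neq0$. This element therefore lies in $tK^\ell_{\mathbf T}$ for some $t\in\mathbf T(\Q)$. Looking at the place $\ell$ gives $t=1$. So $\mu(p^i)$ lies in a compact subgroup, which is absurd. This proves the claim.

Now \eqref{frob} shows that $Y\neq0$ and that $Y\in\Ad(k\alpha^{-n}k'^{-1})\m_\ell$. By Lemma \ref{elladic} there are $O(\ell^{-cn}\Delta_n)$ possibilities for the coset $kK_n'$. This coset determines the reduction of the image of $u$ in $\cS_n$. As $\cZ\to\cS$ is finite, it determines the reduction of $u$ up to $O(1)$ choices. Distinct good points have distinct reductions, so we have the required bound.

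\emph{Step 4 (The case where $\M$ is of abelian type).} Identify $D_M$ with the domain of a Hodge type datum parametrizing principally polarized abelian varieties $A_x$, with first homology $\Lambda$. A connected Shimura variety of this datum and the relevant component of $Z$ have a common finite \'etale cover over $\Qb$. Let $g\in\mathcal B_n$. By Proposition \ref{heights} and \eqref{step}, the variety $A_{x(g)}$ is defined over a field of degree $O(\Delta_n)$ and has Faltings height $O(n)$.

As in \eqref{extra}, the space $V'=\End(\End\Lambda_\Q)$ contains a Hodge tensor at $x(g)$ which is not Hodge on all of $D_M$. By Theorem \ref{mw} and Minkowski's second theorem, the Hodge tensors in $V'$ are spanned by integral ones of Hodge norm $e^{O(n)}$. Since $x(g)$ stays in a compact set, one of these gives an integral point $t_g$ of multiplicative height $e^{O(n)}$ such that $((g,t_g),g\,x(g))$ lies in the definable set
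\[
\Xi=\big\{((g,t),g\,x(g)):\ g\in U,\ t\in V'_\R\cap\Fil^0_{x(g)},\ t\notin\Fil^0_{x}\text{ for some }x\in D_M\big\}.
\]
The element $g$ also has multiplicative height $e^{O(n)}$.

Fix $x'\in D$ and a non-zero $Y$ in the Lie algebra of its Mumford-Tate group. If $g\,x(g)=x'$, then $Y\in\Ad(g)\m$. For $g\in\mathcal B_n$ we can write $g\in k\alpha^{-n}k'^{-1}(K_\ell\cap\M(\Q_\ell))$ with $k\in K_\ell$ and $k'\in\Omega_\eta$. The coset $kK_n'$ determines $gK$, and hence $g\in U$. By Lemma \ref{elladic}, the point $x'$ comes from $O(\ell^{-cn}\Delta_n)$ elements of $\mathcal B_n$. So the second coordinates $g\,x(g)$ take $\gg\ell^{cn}$ values.

For large $n$, Theorem \ref{pw} gives a path in $\Xi$ along which $(g,t)$ is semi-algebraic and $g\,x(g)$ is not constant. After restricting the path, we may assume that it is real analytic and that the complex Zariski closure of $(g,t)$ is an irreducible curve $\mathcal C$. The second coordinate lies in
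\[
\{gx:\ (g,t)\in\mathcal C,\ x\in\check D_M,\ t\in\Fil_x^0\}.
\]
For all but finitely many points of $\mathcal C$, the condition on $x$ is non-trivial. So this constructible set has dimension at most $\dim D_M=q-d$. By Lemma \ref{as}, the set $s(U)$ meets $X^\anom$, a contradiction. \qed

\begin{remark}\label{obstacle}
In Step 3, the torus $\mathbf T$ serves only to show that $f\neq1$. To treat semisimple $\M$ in the same way, one would have to show that few intersection points reduce to points with trivial $\ell$-adic Frobenius.
\end{remark}

\subsection{Proof of Theorem \ref{main}}
Pass to the adjoint datum. This changes neither the domains nor Hodge genericity in $D_M$, and elements of $\G^\ad(\Q)^\dagger$ lift to $\G(\Q)^+$. After replacing $S$ by a finite \'etale cover, $\Phi$ is a morphism to $\Sh$, by Borel's theorem. Let $X$ be the closure of its image. On a dense Zariski open subset of $S$, the map $\Phi:S\to X$ is smooth, hence open. So it suffices to find, in any open subset of $X$, an isolated point of $\pi^{-1}(X)\cap gD_M$ which is Hodge generic in $gD_M$, with $g\in\G(\Q)^\dagger$. The components of the fibre of $\Phi$ over its image are typical special subvarieties of the required kind.

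Choose a smooth point of the open subset outside $X^\anom$, and a real translate of $D_M$ through a lift of it. By Lemma \ref{as} the intersection is isolated there. The dimensions are complementary, so all nearby translates also meet $\pi^{-1}(X)$ near this point. By Sard's theorem almost all of them meet it transversally. Now apply Theorem \ref{local} and \eqref{equi}. \qed

\subsection{Proof of Theorem \ref{dichotomy} and Corollary \ref{exceptional}}
The implications (iii)$\Rightarrow$(i)$\Rightarrow$(ii) are immediate. If the inequality in (ii) is strict, then (iii) follows from Theorem \ref{kuthm}. By Theorem \ref{main}, it remains to find a strict sub-datum of maximal dimension which satisfies (a) or (b).

Sub-data of a datum of abelian type are of abelian type. So we may assume that $(\G,D)$ is not. By \cite[\S2.3]{deligne}, $\HH$ then has type $E_6$, $E_7$ or $D_m$ with $m\geq4$. In type $D_m$, apart from triality, $\HH$ comes from a skew-hermitian form over a quaternion algebra. Its non-compact real forms are $SO(2m-2,2)$ and $SO^*(2m)$, and the latter occurs at some place.

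\emph{Step 1 (A large sub-datum).} Assume that $\HH$ is not a triality form. There is a totally imaginary quadratic extension $F'/F$ over which $\HH$ has a maximal parabolic subgroup with Levi factor as in the table below. This follows from the Hasse principle \cite[Ch. 6]{pr} and the tables of \cite{tits}:
\begin{itemize}
\item In type $E_7$, choose $F'$ to split the Tits algebra. Then $\HH_{F'}$ is split.
\item In type $D_m$, choose $F'$ to split the quaternion algebra. The resulting quadratic form is isotropic.
\item In type $E_6$, let $F'$ be the field over which $\HH$ becomes an inner form. Then $\HH_{F'}$ is split or has index ${}^1E_{6,2}^{16}$.
\end{itemize}
\[
\begin{array}{c|c|c|c}
\text{real form}&\text{Levi factor}&\text{dimension of the domain}&\text{dimension of the sub-domain}\\\hline
E_{7(-25)}&E_6T_1&27&16\\
E_{6(-14)}&A_5T_1&16&8\\
SO(2m-2,2)&D_{m-1}T_1&2m-2&2m-4\\
SO^*(2m)&D_{m-1}T_1&m(m-1)/2&(m-1)(m-2)/2
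\end{array}
\]
The sub-domains in the last column are those of $E_{6(-14)}$, $SU(4,2)$, $SO(2m-4,2)$ and $SO^*(2m-2)$.

At each real place $\tau$ of $F$, choose a cocharacter of the given type in a compact maximal torus. At the non-compact places, choose it so that its centralizer has the listed sub-domain. The associated complex parabolic subgroup is opposite to its conjugate, and its $\HH_\tau(\R)^+$-orbit is open. The flag variety over $F'$ is rational. By weak approximation there is a parabolic subgroup $\mathbf P$ over $F'$ which lies in all these orbits. Then $\LL=\mathbf P\cap\overline{\mathbf P}$ is defined over $F$ and gives a strict sub-datum $(\M',D')$ with the listed factors. In particular
\[
\dim D'\geq\tfrac12\dim D .
\]

In type $E_6$ this sub-datum has type $A$, so it satisfies (b). In the other types it satisfies (a), because the Hodge cocharacter does not factor through $\LL^\der$. Indeed, in type $E_7$ this cocharacter has non-zero class in $\pi_1(\HH_\C)=\Z/2$, whereas $\pi_1(\LL^\der_\C)$ has odd order. At a place of type $SO^*(2m)$ its weights in the standard representation are $\pm\frac12$, whereas the Lie algebra of $\LL^\der$ kills a non-zero vector.

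\emph{Step 2 (Comparison).} Let $(\M,D_M)$ be a strict sub-datum. For each real place $\tau$, let $\M_\tau$ be the image of $\M_\C$ in $\HH_{\tau,\C}$. These subgroups are permuted transitively by $\mathrm{Aut}(\C)$.

Suppose first that $\M_\tau=\HH_{\tau,\C}$. By Goursat's lemma, $\M_\C$ is a product of diagonals over a Galois-stable partition of the places into blocks of size at least two. So $\HH$ descends and $\dim D_M\leq\frac12\dim D$. By our hypothesis $\HH$ is not a triality form, and $\dim D_M\leq\dim D'$.

Suppose now that all the $\M_\tau$ are proper subgroups.
\begin{itemize}
\item In type $D_4$, no simple factor of $\M_\C$ has type $E_6$, $E_7$ or $D_{m'}$ with $m'\geq4$. So (b) holds.
\item In type $E_6$, suppose that (a) and (b) both fail. Then $\M_\tau$ is semisimple and has a factor of type $D_4$ or $D_5$. The connected centralizer of such a subgroup of $E_6$ is a torus \cite{dynkin}. So this factor is all of $\M_\tau$, and $\pi_1(\M_\tau)$ is a $2$-group. But at a non-compact place the Hodge cocharacter has non-zero class in $\pi_1(\HH_\C)=\Z/3$, a contradiction. This also proves Corollary \ref{exceptional}(ii).
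\item In types $E_7$ and $D_m$ with $m\geq5$, we use the classification of totally geodesic complex submanifolds \cite{ihara} (see also \cite{bo}). A proper one has dimension at most the entry in the last column of the table. The only exception is the domain of $SO(2m-3,2)$ inside that of $SO(2m-2,2)$. If it occurred, every $\M_\tau$ would have type $B_{m-1}$, and its Lie algebra would kill a non-zero vector of the standard representation. As in Step 1, this is impossible at a place of type $SO^*(2m)$. Hence $\dim D_M\leq\dim D'$.
\end{itemize}
In every case, either $(\M,D_M)$ satisfies (a) or (b), or $(\M',D')$ is defined and has at least the same dimension. This proves Theorem \ref{dichotomy}. In type $E_7$ it also gives $c(\G,D)=(27-16)k$, which is Corollary \ref{exceptional}(i). \qed

\end{document}
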